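# Quantum cohomology of Fano spherical varieties and quantum Toda lattices

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be the product of a simply connected semi-simple complex group and a torus, $B$ a Borel subgroup with unipotent radical $U$, and $T\subset B$ a maximal torus. A $G$-variety $X$ is *spherical* if it has an open $B$-orbit $X^\circ$. We say that $X$ is *of Borel type* if the stabilizer of $X^\circ$ in $G$ is $B$. **Throughout, $X$ is a smooth Fano spherical variety of Borel type.** Examples are $G/B$, toric Fano manifolds, complete quadrics, and all smooth Fano equivariant compactifications of reductive groups and of quasi-split symmetric spaces.

Kim [K] proved that the quantum cohomology ring and the quantum $\mathcal D$-module of $G/B$ are presented by the Toda lattice of the Langlands-dual group. We show that the same lattice governs every such $X$, once it is coupled to an explicit exponential attached to the $B$-stable divisors.

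Let $\mathbb D$ be the finite set of $B$-stable prime divisors of $X$. Those which are not $G$-stable are called *colors*, and have type $a$, $2a$ or $b$ (Section 2). Put
$$w_D=\begin{cases}1& D \text{ is $G$-stable or of type } a,\\ 2& D\text{ is of type }2a,\\ 0& D\text{ is of type }b.\end{cases}$$
Let $Y=X\times G/B$, $\Pi=\operatorname{Pic}^G(Y)$ and $N=\operatorname{Hom}(\Pi,\mathbb Z)$. The lattice $\Pi$ contains $\operatorname{Pic}^G(X)$ and the classes $p_\chi$ on $G/B$ attached to the weights $\chi$. It also contains the $G$-stable divisors $G\cdot(D\times\{B\})$, which we denote by $D$ again. For $\xi\in N_{\mathbb C}$ write $\xi_D=\langle D,\xi\rangle$.

The lattice $N$ contains $H_2(X,\mathbb Z)$ and the coroot lattice $H_2(G/B,\mathbb Z)$. Among the monomials $e^\nu$, $\nu\in N$, we thus find the Novikov variables $Q^d=e^d$ of $X$ and $q_i=e^{\alpha_i^\vee}$ of $G/B$. Consider the irreducible variety
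$$Z=\{(y,\xi)\in(\mathbb C^\times)^{\mathbb D}\times N_{\mathbb C}:\ \xi_D=w_Dy_D\text{ for all }D\}.$$
We regard $\omega\in\Pi_{\mathbb C}$ as the function $\langle\omega,\xi\rangle$ on $Z$, and $e^\nu$ as the function $\prod y_D^{\nu_D}$. An element $f$ of $H_G=H_G^*(pt)$ is a Weyl-invariant polynomial in the $p_\chi$. Let $\Sigma_f(p,q)$ be the corresponding integral of the dual Toda lattice, and $\hat\Sigma_f$ its quantization.

**THEOREM I.** *Let $R$ be the subalgebra of the small quantum cohomology $QH_G^*(X)$ generated by $H_G[Q]$ and $H^2_G(X)$. There is a ring homomorphism*
$$\psi:R\to\mathbb C[Z],\qquad Q^d\mapsto\prod_D y_D^{D\cdot d},\quad \omega\mapsto\langle\omega,\xi\rangle,\quad f\mapsto\Sigma_f(p,q),$$
*whose kernel is a minimal prime. It is injective under the following condition:*

$(*)$ *$H^2_G(X)$ separates the $T$-fixed points, and no two tangent weights at a fixed point are negatively proportional.*

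If $H^*(X)$ is generated by $H^2(X)$, then $R=QH_G^*(X)$. Under $(*)$ we then have a presentation of this ring, and hence of $QH^*(X)$.

The main result concerns differential equations and needs no extra condition. Let $u$ be a variable in the subspace $\{u_D=0\text{ for all }D\}$ of $N_{\mathbb C}$. On formal series $\sum a_\nu e^\nu$ the monomials act by multiplication, and $\omega\in\Pi_{\mathbb C}$ acts by $\hat\omega e^\nu=\langle\omega,u+\hbar\nu\rangle e^\nu$. In particular the operators $\hat\Sigma_f$ act. With $0^0=1$, put
$$F=\sum_{\nu\in N,\ \nu_D\ge0}e^\nu\prod_{D\in\mathbb D}\frac{w_D^{\nu_D}}{\nu_D!\,\hbar^{\nu_D}}.\tag{1}$$
Let $\mathcal D$ be the algebra of differential operators generated over $H_G[\hbar,Q]$ by the $\hat\omega$, $\omega\in H_G^2(X)$. Here $[\hat\omega,Q^d]=\hbar(\omega\cdot d)Q^d$, and $\hat\omega=\omega$ if $\omega\in H_G$. Let $\mathcal D$ act on series, with $f\in H_G$ acting as $\hat\Sigma_f$.

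**THEOREM II.** *The equivariant quantum $\mathcal D$-module of $X$ is isomorphic to $\mathcal D\cdot F$. That is, an operator $P\in\mathcal D$ annihilates the equivariant $J$-function of $X$ if and only if $PF=0$.*

*Remark.* 1. For $X=G/B$ these are the equivariant forms of Theorems I and II of [K], which we use in the proof. For toric $X$ they are Givental's theorem [G2].

2. Other extensions of [K] treat $G/P$ (Peterson; see [R], [C]), Schubert varieties [LRY] and flag bundles [CK]. Horospherical varieties of Picard rank one are treated in [GPPS]. I know of no earlier result covering the class considered here.

3. Teleman [Te] proposed that every Hamiltonian $G$-manifold defines a Lagrangian in the Toda space. Our map $\Phi$ in Section 4 is modelled on Woodward's quantum Kirwan map [W] and Iritani's Fourier transform [I2]. Its construction uses Givental's graph spaces [G1], equivariant volumes as in [Bra], and a stable-map version of the spaces of [GN], [SW].

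4. The theorems do not reach non-Fano varieties, or spherical varieties that are not of Borel type. I also do not know whether the second half of $(*)$ is needed.

*Structure of the paper.* Section 2 collects facts on Toda lattices and spherical varieties, and studies $F$ and $Z$. Section 3 proves two irreducibility statements in quantum cohomology. The theorems are proved in Section 4 and illustrated in Section 5. Section 6 gives a closed formula for the $J$-function of a wonderful variety at its closed orbit.

## 2. Toda lattices and spherical varieties

By [K, Lemma 2], $f\mapsto\hat\Sigma_f(\hat p,q,\hbar)$ is an algebra homomorphism, defined over $\mathbb Q$. It is homogeneous for $\deg q_i=2$, and $\hat\Sigma_f\equiv f(\hat p)$ modulo $q$. A positive definite invariant form gives the Hamiltonian
$$\hat H=(\hat p,\hat p)-\sum_i(\alpha_i^\vee,\alpha_i^\vee)q_i .$$
In the equivariant quantum $\mathcal D$-module of $G/B$ one has ([K, §§4, 6], [Bra])
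$$\hat\Sigma_f\cdot1=f\cdot1.\tag{2}$$

We use the following standard facts on spherical varieties ([Ti, §§29–30], [L], [Bri]).

**(S1)** For a suitable choice of $T$, the complement of the colors in $X$ is $B$-isomorphic to the product of $U$ and a toric $T$-variety. Hence there is $o\in X^\circ$ whose stabilizer in $B$ is a subgroup $T_0\subset T$. The open orbit of $Y$ is $G\cdot y_0=G/T_0$, where $y_0=(o,B)$.

**(S2)** Let $\Lambda$ be the character lattice of $T/T_0$. For $\chi\in\Lambda$ let $\rho_D(\chi)$ be the order along $D$ of the $B$-eigenfunction of weight $\chi$. Then $\Pi$ is generated by the $D$ and the $p_\chi$, subject to
$$p_\chi=\sum_D\rho_D(\chi)D\qquad(\chi\in\Lambda).\tag{3}$$
The $D$ are therefore independent in $\Pi$, and $\Pi/\sum\mathbb ZD$ is the character group of $T_0$. So $u$ is the equivariant parameter of $T_0$. Since $X$ is complete, every nonzero $\chi\in\Lambda_{\mathbb R}$ has $\rho_D(\chi)>0$ for some $D$.

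**(S3)** Let $P_i$ be a minimal parabolic subgroup. The stabilizer $H$ of $o$ in $P_i$ has an open orbit in $P_i/B=\mathbb P^1$, and its other orbits correspond to the colors moved by $P_i$. The complement of the open orbit is one of the following:

- two fixed points, giving two colors of type $a$;
- two points exchanged by $H$, giving one color of type $2a$;
- one point, giving one color of type $b$.

Accordingly, $q_i$ equals $y_Dy_{D'}$, $y_D^2$ or $y_D$ on $Z$.

**(S4)** Let $\mathfrak a\subset\operatorname{Lie}T$ be a complement to $\operatorname{Lie}T_0$. The determinant of the action map $\operatorname{Lie}U\oplus\mathfrak a\to T_X$ has divisor $\sum m_DD$, where $m_D=2$ for type $b$ and $m_D=1$ otherwise. Its weight is the sum of the positive roots, so $c_1^G(Y)=\sum m_DD$.

There is also an ample divisor $A=\sum a_DD$ on $Y$ with all $a_D>0$. To see this, take a $B$-eigensection of an ample $G$-line bundle on $X$ that vanishes exactly on $X\setminus X^\circ$. The stabilizer of the line it spans preserves $X^\circ$, so it equals $B$. The weight is therefore regular dominant, and the section defines an invariant section of an ample bundle on $Y$.

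The divisors $D$ and their canonical sections define a morphism $[Y/G]\to[\mathbb C^{\mathbb D}/\hat T]$, where $\hat T=\operatorname{Hom}(\Pi,\mathbb C^\times)$. Let $Y^1$ be the union of $G\cdot y_0$ and the open orbits of those $D$ with $w_D\neq0$.

**LEMMA 1.** *On $[Y^1/G]$ this morphism is representable and étale. It is an isomorphism over the open point. If $w_D\ne0$, it has $w_D$ points over the generic point of the hyperplane indexed by $D$. Every point at which $\sum m_DD$ has multiplicity one lies in $Y^1$.*

*Proof.* We have $[Y/G]=[X/B]$. At a simple zero of the determinant in (S4), the $B$-orbit has codimension one. This gives the last claim. The claim about the open point follows from (S2).

Let $w_D\ne0$ and let $D^\circ$ be the open $B$-orbit in $D$. The stack $[(X^\circ\cup D^\circ)/B]$ has a surjective étale chart $[\mathbb C/H']$ which is an isomorphism over $D^\circ$. Here $H'$ acts through a surjective character whose kernel has index $w_D$ in $T_0$. For $G$-stable $D$ this is the toric chart of (S1). For a color, take the subgroup $H'\subset H$ fixing both points in (S3), and remove one of the two points.

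The target is locally $[\mathbb C/\hat T_D]$, where $\hat T_D$ acts through a surjective character with kernel $T_0$. The composite is induced by a homomorphism $H'\to\hat T_D$ which respects the characters and is the inclusion on their kernels. This homomorphism is injective of index $w_D$, so the composite is finite étale of degree $w_D$. □

We shall need a deformation of $F$. For $\xi\in N_{\mathbb C}$ with $\xi_D=0$ for all colors, let $F^\xi$ have coefficients
$$F^\xi_\nu=\prod_{w_D=0}\delta_{\nu_D,0}\prod_{w_D\ne0}w_D^{\nu_D}\frac{\prod_{c\le0}(\xi_D+c\hbar)}{\prod_{c\le\nu_D}(\xi_D+c\hbar)}.$$
Operators act on $F^\xi$ with $\xi$ in place of $u$. Note that $F^u=F$.

**LEMMA 2.** *Let $P=\sum_\mu a_\mu(\hat\omega,\hbar)e^\mu$ be a finite sum, with $\mu\in N$ and polynomial $a_\mu$, such that $PF=0$. Then $PF^\xi=0$, and the symbol $P|_{\hbar=0}$ vanishes on $Z$.*

*Proof.* Put $\eta=\xi+\hbar\nu$ and $b=(\nu_D)_{w_D=0}$. Let $m$ be a lower bound for all $\mu_D$. Then $(PF^\xi)_\nu=g_\nu R_b(\eta,\hbar)$, where
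$$R_b=\sum_\mu a_\mu(\eta,\hbar)\prod_{w_D\ne0}w_D^{-\mu_D}\prod_{c=m}^{\mu_D-1}(\eta_D-c\hbar).$$
The sum is over those $\mu$ with $\mu_D=b_D$ whenever $w_D=0$. The factor $g_\nu$ is nonzero if $\xi=u$ and the remaining $\nu_D$ are large.

The $D$ are independent in $\Pi$, so the resulting points $(u+\hbar\nu,\hbar)$ are Zariski dense in the subspace $\{\eta_D=\hbar b_D\text{ for }w_D=0\}$. Hence $R_b$ vanishes on that subspace, and $PF^\xi=0$. Now set $\hbar=0$ and $\eta_D=w_Dy_D$. Up to an invertible monomial, $R_b$ becomes the part of the symbol indexed by $b$. □

**LEMMA 3.** *The map $H_G[Q]\to\mathbb C[Z]$ of Theorem I is injective.*

*Proof.* Specialize $QH_T^*(G/B)$ at a real equivariant parameter $\lambda$ and at $q_i>0$. Let $p_i$ correspond to the fundamental weights. By the Chevalley formula [M], the matrix of $p_i\circ$ in the Schubert basis has a real diagonal independent of $q$. Its other entries are polynomials in $q$ with nonnegative coefficients. The two entries joining $v$ and $vs_i$ are $1$ and $q_i$, so $\sum p_i\circ$ is irreducible.

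By the Perron–Frobenius theorem these commuting matrices have a common positive eigenvector, depending smoothly on $q$. Let $r_\chi(q)$ be the eigenvalue of $p_\chi\circ$. It has the following properties, where $C$ denotes constants depending on $\lambda$.

- By (2), $\Sigma_f(r,q)$ is the value of $f\in H_G$ at $\lambda$.
- The $r_i$ are bounded when all $q_j\le1$.
- The rows of $1$ and $s_i$ give $r_i\ge\sqrt{q_i}-C$.
- The form $\sum r_i\,d\log q_i$ is closed, because $q_j\partial_{q_j}(p_i\circ)=q_i\partial_{q_i}(p_j\circ)$.

Let $\mathcal W$ be a primitive of this form. Integrate from $q=1$, first decreasing the small coordinates and then increasing the large ones. This gives
$$\mathcal W(q)\ge2\sum\sqrt{q_i}-C\Big(1+\sum|\log q_i|\Big).$$

Given positive values of the $Q^d$, choose a positive $y^0$ realizing them. For $\chi\in\Lambda_{\mathbb R}$ put $y_D=y^0_D\exp\rho_D(\chi)$. By (3) this leaves $Q$ unchanged and adds $\langle\chi,\alpha_i^\vee\rangle$ to $\log q_i$. Let $\chi_0$ be the central component of $\chi$, and consider
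$$\Theta(\chi)=\sum_D w_Dy_D+\mathcal W(q)+r_{\chi_0}.$$
The last term is linear in $\chi$. Each $y_D$ with $w_D=0$ is one of the $q_i$. By (S2), $\Theta$ therefore tends to $+\infty$ at infinity and has a minimum.

At the minimum, $\sum w_D\rho_D(\chi')y_D+r_{\chi'}=0$ for all $\chi'\in\Lambda$. By (3), the conditions $\xi_D=w_Dy_D$ and $\langle p_\chi,\xi\rangle=-r_\chi$ define a point of $Z$. By homogeneity, $\Sigma_f$ takes there the value of $f$ at $-\lambda$. So the image of $Z$ contains all points with real $\lambda$ and positive $Q$, and is Zariski dense. □

## 3. Quantum cohomology

Since $X$ is Fano, the small quantum product $\circ$ is defined on $QH_G^*(X)=H_G^*(X)\otimes\mathbb C[Q]$, a finite free $H_G[Q]$-module. Put $\partial_\omega Q^d=(\omega\cdot d)Q^d$. The algebra $\mathcal D$ acts on $\mathcal M(X)=QH_G^*(X)[\hbar]$ by $\hat\omega\mapsto\nabla_\omega=\hbar\partial_\omega+\omega\circ$.

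*Definition.* As in [K], the quantum $\mathcal D$-module of $X$ is $\mathcal D/\mathcal I$, where $\mathcal I$ is the annihilator of $1\in\mathcal M(X)$.

The set $X^T$ is finite. Let $\lambda$ be the equivariant parameter of $T$, and let $\delta_x$, $x\in X^T$, be the idempotents of localized equivariant cohomology. We need three known facts.

**(Q1)** [G1] There is a homogeneous fundamental solution $M=1+O(Q)$ whose coefficients are rational in $(\lambda,\hbar)$, such that $M\nabla_\omega=(\hbar\partial_\omega+\omega)M$. It equals $1+O(\hbar^{-1})$ at $\hbar=\infty$, and it preserves the pairing $\int a(-\hbar)b(\hbar)$. The $J$-function is $J=M1$, so its annihilator is $\mathcal I$.

**(Q2)** In the basis $\delta_x$ we have $M=\exp(\theta/\hbar)M_+$. Here $\theta=O(Q)$ is diagonal and independent of $\hbar$, and $M_+=1+O(Q)$ has coefficients regular at $\hbar=0$. This is due to Givental [G3]. For arbitrary actions it follows by differentiating [FL, Theorem 3.5(1)], which says that $J$ restricts at each fixed point to the Givental cone of a point.

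**(Q3)** [I1, Theorem 3.14] For a cocharacter $\mu$ define
$$(\mathcal S_\mu v)_x=Q^{d_x(\mu)}\Delta_{x,\mu}\,v_x(\lambda+\hbar\mu),\qquad \Delta_{x,\mu}=\prod_\gamma\frac{\prod_{c\le0}(\gamma+c\hbar)}{\prod_{c\le\gamma(\mu)}(\gamma+c\hbar)}.$$
Here $\gamma$ runs over the tangent weights at $x$, and $\omega\cdot d_x(\mu)-\omega|_x(\mu)$ is independent of $x$. The shift operator $\mathbb S_\mu=M^{-1}\mathcal S_\mu M$ is a semilinear automorphism of $H_T^*(X,\mathbb R)[\hbar,Q^{\pm1}]$. It commutes with each $\nabla_\omega$ up to an additive constant. Its polynomiality in $Q$ follows from homogeneity, since $X$ is Fano.

Let $\mathbb K=\mathbb R(\lambda,\hbar,Q)$ and $V=H_T^*(X,\mathbb R)\otimes_{\mathbb R[\lambda]}\mathbb K$. By a submodule of $V$ we mean a $\mathbb K$-subspace stable under all $\nabla_\omega$.

**PROPOSITION 1.** *The submodule of $V$ generated by $1$ is simple.*

*Proof.* Embed $\mathbb K$ in a Novikov field $\hat{\mathbb K}$ of series in $Q$ over $\mathbb R(\lambda,\hbar)$. For a submodule $L$ put $\hat L=M(L\otimes\hat{\mathbb K})$. Call the map $\omega\mapsto\omega|_x$ the *exponent* of $x$.

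Let $v=\delta_x+\sum v_{x'}\delta_{x'}$ belong to the reduced echelon basis of $\hat L$. The vector $(\hbar\partial_\omega+\omega-\omega|_x)v$ lies in $\hat L$ and has zero pivot entries, so it vanishes. Hence $v$ is independent of $Q$, and it is supported on points with the exponent of $x$.

Choose $x_0\in X^T$ whose tangent weights lie in an open half-space. It is the unique extremum of a component of an ample moment map, so no other point has its exponent. Thus each $\hat L$ either contains $\delta_{x_0}$ or is orthogonal to it.

From now on let $L$ be the smallest submodule of the first kind. Then $L^\perp$ is the largest submodule of the second kind. These characterizations show that both are homogeneous and stable under all $\mathbb S_\mu$.

*Step 1: $L\cap L^\perp=0$.* For an echelon vector $v$ of $\hat L$, the vector $\mathcal S_\mu v$ is proportional to $v$. So if $v_{x'}\ne0$, then
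$$v_{x'}(\lambda+\hbar\mu)/v_{x'}(\lambda)=\Delta_{x,\mu}/\Delta_{x',\mu}.\tag{4}$$
Let $\chi$ be a primitive character and take $\chi(\mu)=1$. The left side has total order zero along the hyperplanes $\chi+r\hbar=0$, as $r$ runs through any coset of $\mathbb Z$. On the right, a weight $n\chi$ contributes to $\Delta$ one pole (if $n>0$) or one zero (if $n<0$) in each coset of $\frac1n\mathbb Z/\mathbb Z$. Descending induction on $|n|$ shows that $x$ and $x'$ have the same tangent weights once all pairs $\{\gamma,-\gamma\}$ are removed.

Call two fixed points equivalent if they have the same exponent and the same unpaired weights. Let $\pi_x$ be the product of one weight from each pair at $x$. A pair contributes $\pm\gamma/(\gamma+\hbar\gamma(\mu))$ to $\Delta_{x,\mu}$. By (4), $v_{x'}\pi_x/\pi_{x'}$ is invariant under all shifts by $2\hbar\mu$. It is rational and homogeneous of degree zero, so it is a real constant.

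Thus $\hat L$ is spanned by real combinations of the vectors $\pi_x\delta_x$, each combination lying within one equivalence class. These vectors are mutually orthogonal, and equivalent ones have the same nonzero square norm. A definite real form stays nondegenerate on every real subspace. Hence $L\cap L^\perp=0$.

A proper submodule of $L$ is of the second kind and so lies in $L^\perp$. Therefore $L$ is simple.

*Step 2: $1\in L$.* Let $E$ be the projector onto $L$ along $L^\perp$. Then $E=M^{-1}E_0M$, where by Step 1 the operator $E_0$ preserves degrees and is independent of $Q$ and $\hbar$.

Since $E$ commutes with $\nabla_\omega$ and $\mathbb S_\mu$, its ideal of denominators in $\mathbb R[\lambda,\hbar^{\pm1},Q^{\pm1}]$ is stable under the $\partial_\omega$ and under shifts. A nonzero homogeneous ideal with these properties is the unit ideal. So $E$ has entries in that ring, and its constant term $E_0$ preserves $H_T^*(X)$.

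By (Q2), $\exp(-\theta/\hbar)E_0\exp(\theta/\hbar)=M_+EM_+^{-1}$. The right side has bounded pole order at $\hbar=0$, which forces $E_0$ to commute with $\theta$. Hence $E=M_+^{-1}E_0M_+$ is regular at $\hbar=0$. Also $E=E_0+O(\hbar^{-1})$ at infinity, so $E=E_0$.

As $E_0$ preserves $H_T^0(X)$, the vector $E1$ is $0$ or $1$. The first case is excluded by $J|_{x_0}=1+O(Q)$. □

**PROPOSITION 2.** *Under $(*)$, the ring $QH_T^*(X)$ is a domain.*

*Proof.* By (Q1) and (Q2), $M_+|_{\hbar=0}$ diagonalizes the operators $\omega\circ$. Their joint eigenvalues are distinct, so over $\mathbb C(\lambda,Q)$ the ring is generated by divisors and is a product of fields. Each factor corresponds to a nonempty subset $S\subset X^T$.

The same matrix diagonalizes $\mathbb S_\mu|_{\hbar=0}$, with eigenvalues
$$Q^{d_x(\mu)}\Big(\prod_\gamma\gamma^{-\gamma(\mu)}+O(Q)\Big).$$
Their sum over $S$ is the trace on the corresponding factor. It is rational and integral over $\mathbb C[\lambda,Q^{\pm1}]$, so it lies in that ring.

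Choose a generic ample $\omega$ and a generic $\mu$, and let $x\in S$ minimize $\omega|_x(\mu)$. The leading coefficient $\prod\gamma^{-\gamma(\mu)}$ of the sum must be a polynomial. By $(*)$ its factors cannot cancel, so $\gamma(\mu)<0$ for every tangent weight at $x$. Only one fixed point has this property, and so there is only one factor. □

## 4. Quantum $\mathcal D$-module of $X$

The geometric input is the following statement about $Y=X\times G/B$. Its proof is given at the end of this section.

**PROPOSITION 3.** *There is a $\mathbb C[\hbar]$-linear map $\Phi$ from $\mathcal M(Y)$ to formal series $\sum_{\nu\in N}a_\nu e^\nu$, with $a_\nu\in\mathbb C[u,\hbar^{\pm1}]$, such that*
$$\Phi(1)=F,\qquad\Phi(e^\beta a)=e^\beta\Phi(a),\qquad\Phi(\nabla_\omega a)=\hat\omega\,\Phi(a)$$
*for all effective $\beta\in H_2(Y)$ and all $\omega\in\Pi$.*

*Proof of Theorem II.* By the product formula [Be], $\mathcal M(Y)=\mathcal M(X)\otimes_{H_G[\hbar]}\mathcal M(G/B)$. By (2), $f$ and $\hat\Sigma_f$ act in the same way on $1\otimes1$. If $P\in\mathcal I$, then $P$ with each $f$ replaced by $\hat\Sigma_f$ annihilates $1\otimes1$. Applying $\Phi$ gives $PF=0$.

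Thus $\mathcal I$ is contained in the annihilator $\mathcal I'$ of $F$. Both ideals are defined over $\mathbb R$. The quotient $\mathcal I'/\mathcal I$ is a submodule of $\mathcal D\cdot1\subset\mathcal M(X)$, and so is torsion-free over $H_G[\hbar,Q]$.

Suppose it is nonzero. By Proposition 1 it has the same generic rank as $\mathcal D\cdot1$. Then $gF=0$ for some nonzero $g\in H_G[\hbar,Q]$, and we may assume that $\hbar$ does not divide $g$. By Lemma 2, $g|_{\hbar=0}$ vanishes on $Z$. This contradicts Lemma 3. □

*Proof of Theorem I.* Let $g$ be a polynomial in the generators of $R$ which vanishes in $QH_G^*(X)$. Choose $\hat g\in\mathcal D$ with symbol $g$. Then $\hat g\mathcal M(X)\subset\hbar\mathcal M(X)$.

By the Artin–Rees lemma, $\hat g^n\cdot1\in\hbar\mathcal D\cdot1$ for large $n$. So $g^n$ is the symbol of an element of $\mathcal I$. By Theorem II and Lemma 2, $g$ vanishes on $Z$. Hence $\psi$ is well defined.

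Its kernel is prime and meets $H_G[Q]$ trivially, by Lemma 3. Since $R$ is finite over $H_G[Q]$, the kernel is a minimal prime. Under $(*)$ it is zero by Proposition 2. □

*Proof of Proposition 3.*

*Step 1: the moduli space.* For $\nu\in N$ let $\mathcal K_\nu$ classify the following data:

- a $G$-bundle $\mathcal P$ on $\mathbb P^1$, trivialized at $\infty$;
- a genus zero stable map $s:C\to\mathcal P\times_GY$ of degree one over $\mathbb P^1$, and of degree $\nu$ on the line bundles in $\Pi$.

We require that $C\to\mathbb P^1$ be an isomorphism near $\infty$ and that $s(\infty)=y_0$. The curve $C$ consists of a main component and vertical bubbles.

The group $T_0\times\mathbb C^\times$ acts by changing the trivialization and rotating $\mathbb P^1$. We normalize the equivariant parameter of $\mathbb C^\times$ by $[0]-[\infty]=\hbar$. The usual obstruction theory, relative to the smooth stack of pairs $(\mathcal P,C)$, has virtual dimension
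$$v=\langle c_1^G(Y),\nu\rangle=\sum m_D\nu_D.$$

The main component has nonnegative $A$-degree, so the bubbles have total $A$-degree at most $\langle A,\nu\rangle$. The $B$-reduction of $\mathcal P$ given by the main component thus has one of finitely many degrees, and $\mathcal K_\nu$ is of finite type. An automorphism of $\mathcal P$ preserving the main component is generically $T_0$-valued. Its invariants under conjugation are constant on $\mathbb P^1$ and it is trivial at $\infty$, so it is trivial. Hence $\mathcal K_\nu$ is a Deligne–Mumford stack.

Contracting the bubbles as in [G1], [PR] gives an equivariant morphism
$$\operatorname{div}:\mathcal K_\nu\to\operatorname{Sym}^{\langle A,\nu\rangle}\mathbb A^1.$$
It records the intersection of the main component with $A$, together with the position of each bubble weighted by its $A$-degree.

We claim that $\operatorname{div}$ is proper. Take a family over the generic point of a discrete valuation ring $\mathcal O$, and suppose that its divisor extends. Let $\Omega\subset\mathbb P^1_{\mathcal O}$ be the complement of the extended divisor. Over the generic fiber of $\Omega$ the map lies in $G/T_0$, so it defines a $T_0$-torsor trivialized at $\infty$.

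This torsor extends uniquely to $\Omega$ together with its trivialization. Indeed, a line bundle extends, and its trivialization at $\infty$ fixes the twist by the special fiber. A $\mu_n$-torsor is a line bundle with a trivialization of its $n$-th power, so it extends as well.

Now $\mathcal P$ is defined outside finitely many points of a regular surface. Since $G$ is reductive, it extends uniquely. After a finite base change, the stable map to the projective family $\mathcal P\times_GY$ also extends uniquely, with no bubbles over $\Omega$. Every extension with the prescribed divisor arises in this way. This proves the claim.

We integrate over $\mathcal K_\nu$ by pushing forward along $\operatorname{div}$ and localizing at the origin of the symmetric power. Let $\mathcal K_{\nu,n}$ be the space with $n$ marked points. It has evaluation maps $\operatorname{ev}_i$ to $[Y/G]$ and $\pi_i$ to $\mathbb P^1$. For $a\in H_G^*(Y)$ put
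$$\Phi(a)_\nu=\int_{[\mathcal K_{\nu,1}]^{vir}}\operatorname{ev}_1^*a\cdot\pi_1^*[0],$$
and extend linearly over $\hbar$ and the Novikov variables of $Y$.

*Step 2: $\Phi(1)=F$.* By the divisor axiom, $\Phi(1)_\nu=\int_{[\mathcal K_\nu]^{vir}}1$.

For a point $t$ in the support of $\operatorname{div}(s)$, let $\kappa(t)$ be the intersection multiplicity of the main component with $\sum m_DD$ at $t$, plus the Chern number of the bubbles over $t$. Then $\sum_t\kappa(t)=v$. Since $Y$ is Fano, $\kappa(t)\ge1$.

A rational curve meeting the open orbit is free, so it has Chern number at least $2$. Therefore $\kappa(t)=1$ exactly when there is no bubble over $t$ and the main component meets a single $D$, transversally, with $m_D=1$. Call $s$ *simple* if this holds at every $t$.

The image of $\operatorname{div}$ consists of divisors with at most $v$ distinct points. Those with exactly $v$ points come precisely from the simple maps. So the image has dimension at most $v$, and the nonsimple maps have an image of smaller dimension. The equivariant cycle $\operatorname{div}_*[\mathcal K_\nu]^{vir}$ has dimension $v$, and hence is determined by the simple locus.

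This locus is empty unless all $\nu_D\ge0$, with $\nu_D=0$ in type $b$. Assume these conditions. Maps of degree $\nu$ from $\mathbb P^1$ to $[\mathbb C^{\mathbb D}/\hat T]$, based at $(1,\dots,1)$, are tuples of monic polynomials. They form the space $\prod_D\operatorname{Sym}^{\nu_D}\mathbb A^1$.

By Lemma 1, the simple maps are exactly the lifts to $[Y^1/G]$ of tuples whose roots are all distinct. A lift amounts to choosing one of $w_D$ points over each root belonging to $D$. The simple locus is therefore étale of degree $\prod w_D^{\nu_D}$ over this configuration space. In particular it is smooth of dimension $v$, and its virtual class is its fundamental class.

The equivariant volume of $\operatorname{Sym}^n\mathbb A^1$ is $1/(n!\,\hbar^n)$. We obtain (1).

*Step 3: the differential equation.* The divisor axiom gives
$$\int_{[\mathcal K_{\nu,2}]^{vir}}\operatorname{ev}_1^*a\cdot\pi_1^*[0]\cdot\operatorname{ev}_2^*\omega\cdot\pi_2^*([0]-[\infty])=\hbar\langle\omega,\nu\rangle\Phi(a)_\nu.$$
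The term containing $[\infty]$ equals $\langle\omega,u\rangle\Phi(a)_\nu$, because $s(\infty)=y_0$.

In the term containing $[0]$ we may replace $\pi_2^*[0]$ by the pullback of the diagonal of $\mathbb P^1\times\mathbb P^1$. That pullback is the boundary divisor on which both marked points lie on one vertical tail. By the splitting axiom this term equals $\Phi(\omega\circ a)_\nu$.

Thus $\Phi(\omega\circ a)=\hat\omega\Phi(a)$ for $a\in H_G^*(Y)$. The Leibniz rule gives the general case. □

## 5. Examples

1) Let $X=G/B$. The colors are the Schubert divisors, all of type $b$. If $\omega_i$ is the class on $X$ of the color moved by $P_i$, then $D_i=\omega_i+p_i$ in $\Pi$. On $Z$ we get $\omega_i=-p_i$ and $Q_i=q_i$. Theorem I says that $QH_G^*(G/B)=\mathbb C[p,q]$, with $f$ acting as $\Sigma_f$. Setting the equivariant parameters to zero in Theorems I and II gives the two theorems of [K].

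2) Let $G=T$ and let $X$ be toric. Then $F=\exp(\sum y_D/\hbar)$. Theorem II gives the hypergeometric system of [G2], and Theorem I gives Batyrev's relations.

3) Let $X$ be the variety of complete quadrics in $\mathbb P^{n-1}$, with $G=\mathrm{SL}_n$. There are $n-1$ colors, all of type $2a$. Let $H_i$ be their classes on $X$, with $H_0=H_n=0$, so that $D_i=H_i+2p_i$ in $\Pi$. The $G$-stable divisors are $E_i=2H_i-H_{i-1}-H_{i+1}$. Writing $d_i=H_i\cdot d$, we have
$$F=\sum_{d,k}Q^dq^k\prod_{i=1}^{n-1}\frac{(2/\hbar)^{d_i+2k_i}\ \hbar^{-E_i\cdot d}}{(d_i+2k_i)!\,(E_i\cdot d)!}.$$

Take $n=3$ and $f=p_1^2-p_1p_2+p_2^2$. Drop the hats and put $A_i=D_i/2$. Comparing coefficients gives
$$q_iF=A_i(A_i-\hbar/2)F,\qquad Q_1Q_2F=E_1E_2A_1A_2F,$$
$$(E_2+\hbar)Q_1F=E_1(E_1-\hbar)A_1F,$$
and the last identity also holds with the indices exchanged. Eliminating the $A_i$ from $\hat\Sigma_fF$, we find that $\mathcal I$ contains
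$$E_1E_2(H_1^2-H_1H_2+H_2^2-4f)-2Q_1E_2(E_2-\hbar)-2Q_2E_1(E_1-\hbar)-4Q_1Q_2.$$
So the quantum products on the variety of complete conics satisfy
$$E_1E_2(H_1^2-H_1H_2+H_2^2)=2Q_1E_2^2+2Q_2E_1^2+4Q_1Q_2.$$

## 6. Wonderful varieties

Suppose in addition that $G$ is semi-simple and $X$ is wonderful. Let $x$ be the point fixed by the opposite Borel subgroup. It lies on no color. Its tangent weights are the positive roots and the spherical roots $\sigma_D=D|_x$ of the $G$-stable divisors. The colors generate the nef cone [Ti, §30].

For nonnegative combinations $k$ of simple coroots, define $j_k$ by $j_0=1$ and the Toda recursion
$$\hbar\big(2(\lambda,k)+\hbar(k,k)\big)j_k=\sum_i(\alpha_i^\vee,\alpha_i^\vee)\,j_{k-\alpha_i^\vee}.$$

**THEOREM III.** *With $\nu=d-k\in N$, we have*
$$J|_x=\sum_{d,k}Q^d\,j_k\prod_{D\text{ a color}}\frac{w_D^{\nu_D}}{\nu_D!\,\hbar^{\nu_D}}\prod_{D\ G\text{-stable}}\frac{\prod_{c\le0}(\sigma_D+c\hbar)}{\prod_{c\le\nu_D}(\sigma_D+c\hbar)},$$
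*where the sum is restricted to $\nu_D\ge0$ for all colors.*

*Proof.* Let $\xi$ be given by restriction of classes to $(x,B)\in Y$, so that $\langle p_\chi,\xi\rangle=-\chi(\lambda)$. For a series $\Gamma\in\mathcal D\cdot F^\xi$ put
$$\langle\Gamma\rangle=\sum_dQ^d\sum_kj_k\Gamma_{d-k}.$$
The inner sum is finite, because each $P_i$ moves a color. The right side of the theorem is $\langle F^\xi\rangle$. The bracket commutes with $Q^d$ and turns $\hat\omega$ into $\hbar\partial_\omega+\omega|_x$.

Summation by parts moves $\hat\Sigma_f$ onto the series $j=\sum j_kq^k$, where $\hat p$ acts on $q^k$ by $\lambda+\hbar k$. The operator is thereby replaced by its image under the anti-automorphism $\hat p\mapsto-\hat p$, $q\mapsto q$. This image commutes with $\hat H$. The eigenseries $j$ of $\hat H$ is unique up to a scalar, so the image acts on it by its leading term $f(-\lambda)$. That scalar is the restriction of $f\in H_G$ to $(x,B)$. Hence the bracket is $\mathcal D$-linear.

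By Theorem II and Lemma 2, $\langle F^\xi\rangle$ is annihilated by $\mathcal I$. It therefore defines a solution of the module $L$ of Proposition 1 with the exponent of $x$. The tangent weights at $x$ lie in an open half-space, so this exponent occurs only once. Thus $\langle F^\xi\rangle$ is a multiple of $J|_x$ by a factor independent of $Q$. Both series have constant term $1$, so they are equal. □
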